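\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\B}{\mathrm{B}}
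\newcommand{\Pow}{\mathsf{P}}
\newcommand{\Nor}{\mathsf{N}}
\newcommand{\PrL}{\mathrm{Pr}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ob}{Ob}

\title{Galois-closedness of Lubin--Tate modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\infty$-category of $K(n)$-local modules over the Lubin--Tate spectrum $E_n$ has no nontrivial $\pi$-finite Galois extensions among presentable $\infty$-categories.
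This settles a conjecture of Keidar at every positive height and every prime, including $2$ and $3$.
The proof shows that every map from $\ZZ/\ell$ to the $K(n)$-local Brauer spectrum of $E_n$ is null.
\end{abstract}

\tableofcontents

\section{Introduction}

A separably closed field has no nontrivial Galois extensions, but its category\footnote{All categories in this paper are $\infty$-categories.} of vector spaces may have some.
The basic example is the category of complex super vector spaces, which Johnson-Freyd interpreted as the Galois closure of $\mathrm{Vect}_{\mathbb C}$, with Galois group $\B\ZZ/2$~\cite{JF}.

Rognes' definition of a Galois extension~\cite{Rog}, in the form given in~\cite{BCSY}, makes sense in any presentably symmetric monoidal category $\cC$.
It applies in particular to the category $\PrL_{\cC}$ of presentable $\cC$-linear categories, whose unit is $\cC$.
Keidar identified faithful Galois extensions with symmetric monoidal functors out of categories of local systems~\cite{KeiRep}.
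Under an orientability hypothesis, he deduced that the $\pi$-finite ones are classified by a pro-anima $\Pi\cC$~\cite[Theorem~A]{KeiChr}.
The unit is called \emph{Galois-closed} if $\Pi\cC$ is contractible.

In chromatic homotopy theory, the role of separably closed fields is played by Lubin--Tate spectra.
Let $E$ be the Lubin--Tate spectrum of height $n\ge 1$ over an algebraically closed field $k$ of characteristic $p$, and let $\cD$ be the category of $K(n)$-local $E$-modules.
For $k=\overline{\FF}_p$, the ring $E=E_n$ has no nontrivial finite Galois extensions by work of Baker--Richter and Mathew~\cite{BR,Mat}.
It has no $\pi$-finite ones either~\cite[Theorem~6.3]{KeiChr}, as a consequence of the chromatic Nullstellensatz of Burklund, Schlank and Yuan~\cite{BSY}.
Keidar conjectured that, in contrast with the case of a field, no new extensions appear after categorification.

\begin{conjecture}[{\cite[Conjecture~1.4]{KeiChr}}]\label{conj}
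For $k=\overline{\FF}_p$, the category $\cD$ is Galois-closed in $\PrL_{\cD}$.
\end{conjecture}

This strengthens the orientability conjecture of Barthel, Carmeli, Schlank and Yanovski~\cite[Conjecture~7.10]{BCSY}.
Keidar proved the analogue at height zero~\cite[Theorem~1.5]{KeiChr}, where invertible linear categories can be classified by the methods of Stefanich~\cite{Ste}.

At positive height there are many more invertible categories.
For instance, Morava $K$-theory admits multiplications for which it is an Azumaya algebra in $\cD$~\cite{Ang,BRS}.
Hopkins and Lurie showed that, at odd primes, the Brauer group of $\cD$ has an infinite filtration whose graded pieces include $\fm^s/\fm^{s+1}$ for all $s\ge 2$, where $\fm\subset\pi_0E$ is the maximal ideal~\cite{HL}.
The problem is to decide whether any of these categories can be a summand of a Galois extension.

\subsection{Main results}

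We prove the conjecture in full.

\begin{alphthm}[Galois-closedness, Theorem~\ref{thm:closed}]\label{thmA}
Conjecture~\ref{conj} holds for every prime $p$ and every height $n\ge 1$. That is, $\Pi\PrL_{\cD}\simeq\mathrm{pt}$.
\end{alphthm}

By~\cite[Propositions~1.9 and~4.5]{KeiChr}, this has the following consequences.

\begin{corollary}
For $k=\overline{\FF}_p$, the category $\PrL_{\cD}$ is $(\mathbb S_{(p)},n+1)$-orientable, and the $p$-primary $\pi$-torsion of the Picard spectrum of $\cD$ is $\tau_{\ge0}\Sigma^{n+1}I_{\mathbb Q_p/\ZZ_p}$.
\end{corollary}

Write $\br$ for the Picard spectrum of $\PrL_{\cD}$.
Its points are all invertible $\cD$-linear categories, with no assumption of compact generation.
Keidar's Kummer theory reduces Theorem~\ref{thmA} to the following statement, which we prove for every algebraically closed $k$.

\begin{alphthm}[Theorem~\ref{thm:null}]\label{thmB}
For every prime $\ell$, every map of spectra $\ZZ/\ell\to\br$ is null.
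\end{alphthm}

Such a map is a symmetric monoidal functor $\ZZ/\ell\to\PrL_{\cD}$, and we study it through its colimit.

\begin{definition}\label{def:ext}
A \emph{$\ZZ/\ell$-graded extension} of $\cD$ is a graded commutative algebra $\cC=\bigoplus_{i\in\ZZ/\ell}\cC_i$ in $\PrL_{\cD}$ whose unit $\cD\to\cC_0$ and multiplications $\cC_i\otimes_{\cD}\cC_j\to\cC_{i+j}$ are isomorphisms.
\end{definition}

Most of the work goes into finding an invertible object of $\cC$ in degree one.
We adapt the synthetic modules of~\cite{HL} to $\cC$.
This splits the problem into finding an invertible object in an abelian category of Milnor modules, and lifting it through a Postnikov tower.
At each step, the obstruction is a homogeneous polynomial on the dual of $\fm/\fm^2$.
For $\ell=p$, the triviality of $\cC_1^{\otimes p}$ says roughly that the product of this polynomial with the linear form $p\in\fm/\fm^2$ is zero.
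The main difficulty is that this equation has nonlinear correction terms at the primes $2$ and $3$.

\subsubsection*{Invertible Milnor modules}

For a suitable dualizable $X\in\cC_1$, the Milnor operations act on the Morava $K$-theory of $X\otimes X^\vee$ by inner derivations.
The elements that implement them give rise to a class $\zeta\in\pi_1\End(X^{\otimes p})$.
We compute the Massey cube of $\zeta$ twice: in a universal graded algebra, and by using that $X^{\otimes p}$ is an $E$-module.
The corrections are power operations of weights $2$ and $3$.
We control the first by Strickland's obstruction to commutativity, and the second by the action of the Morava stabilizer group.

\subsubsection*{Lifting}

The lifting problem is linear from the second stage on.
At the first stage we use a Rees algebra to show that the correction is quadratic, in the spirit of the first unstable Picard differential of Mathew and Stojanoska~\cite{MS}.
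It therefore vanishes for odd $p$. For $p=2$ we again use the stabilizer group.

The stabilizer group is too small for these arguments when $p^n\le 3$.
In those two cases we use the action of $C_p$ on $X^{\otimes p}$.
For $p=3$ we obtain a contradiction from a differential in its Tate spectral sequence, and for $p=2$ from the length of its homotopy fixed points.

\subsubsection*{Strictification}

Given an invertible $L\in\cC_1$ with trivial symmetry, the Sylow $p$-subgroup of $\Sigma_{p^r}$ acts trivially on $L^{\otimes p^r}$.
It follows that the free commutative algebra trivializing $L$ is nonzero.
The chromatic Nullstellensatz then trivializes $\cC$ over a larger field, and we descend to $k$.

\subsection{Organization}

In Section~\ref{sec:milnor}, we construct dualizable objects in a graded extension and set up its synthetic objects.
In Section~\ref{sec:inv}, we find an invertible Milnor module of degree one, and in Section~\ref{sec:lift} we lift it.
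In Section~\ref{sec:strict}, we prove Theorems~\ref{thmA} and~\ref{thmB}.

\section{Milnor modules of a graded extension}\label{sec:milnor}

We fix a prime $\ell$ and a $\ZZ/\ell$-graded extension $\cC$ of $\cD$.
In Section~\ref{ssec:dbl}, we show that $\cC_1$ has a nonzero dualizable object.
In Section~\ref{ssec:syn}, we define synthetic objects and Milnor modules, and in Section~\ref{ssec:post} we describe the Postnikov tower of the synthetic unit.

\begin{notation}
We write $E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $|u|=2$, and put $u_0=p$.
The generators are chosen so that, modulo $(u_0,\dots,u_{i-1})$, the $p$-series starts with $u_ix^{p^i}$. For $i=n$, this defines a unit $u_n$.
We put
\[
V=\fm/\fm^2,\qquad K=E/u_0\otimes\cdots\otimes E/u_{n-1},\qquad K_*M=\pi_*(K\otimes M),
\]
where tensor products of $E$-modules are taken in $\cD$.
The Morava stabilizer group is denoted by $\GG_n$.

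The map $\gl_1E\to k^\times$ has $p$-complete fiber, and $p$ acts invertibly on its target.
It therefore has a unique section, the Teichm\"uller map $\lambda\mapsto[\lambda]$.
The symbol $\pm$ denotes a sign that depends only on conventions.
\end{notation}

We recall some facts from~\cite[\S\S3--4]{StrProd}.
Up to homotopy, $K$ has an associative unital product, which we choose to be commutative if $p$ is odd.
The ring $\Lambda=\pi_*\End_E(K)$ is an exterior algebra over $K_*=k[u^{\pm1}]$ on the Bocksteins $Q_0,\dots,Q_{n-1}$, and these are derivations of degree $-1$.
Since $K_*$ is a graded field, $K_*(-)$ has a K\"unneth isomorphism, and every $K\otimes M$ is a sum of shifts of $K$.
The object $K$ is a compact generator of $\cD$, so $K\otimes-$ is conservative on $\cC$.

\subsection{Dualizable objects}\label{ssec:dbl}

A morphism $f$ is \emph{split} if $fsf\simeq f$ for some $s$.
Split morphisms are closed under retracts and under tensoring with objects.
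The following argument is modeled on Stefanich's treatment of invertible categories over a field~\cite{Ste}.

\begin{lemma}\label{lem:split}
For every morphism $f$ in $\cC$, the morphism $K\otimes f$ is split.
\end{lemma}
\begin{proof}
For $f$ in $\cD$, this holds because $K_*$ is a graded field.
Let $f$ be in $\cC_i$, and choose $x\in\cC_i$ and $y\in\cC_{-i}$ with $x\otimes y\ne0$.
Since $y\otimes f$ lies in $\cD$, the morphism $x\otimes K\otimes y\otimes f$ is split.
A shift of $K$ is a retract of $K\otimes x\otimes y$, so $K\otimes f$ is split.
\end{proof}

\begin{proposition}\label{prop:dbl}
There is a nonzero object of $\cC_1$ which is dualizable in $\cC$.
\end{proposition}
\begin{proof}
The localization $\Mod_E\to\cD$ has a fully faithful $E$-linear left adjoint.
Together with $\cC_1\otimes_{\Mod_E}\cC_{-1}\simeq\cD$, these two functors exhibit $\cC_1$ as a dualizable $\Mod_E$-module.
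It is therefore a dualizable stable category, so it is generated by colimits of sequences of compact morphisms~\cite{Ram}.
Since $K\otimes-$ is conservative, some compact morphism $f$ has $K\otimes f\ne0$.

The morphism $K\otimes f$ is compact, as $K$ is a finite $E$-module, and it is split by Lemma~\ref{lem:split}.
For a splitting $s$, the image of the idempotent $s\circ(K\otimes f)$ is a nonzero compact object $X\in\cC_1$.

The right adjoint of $-\otimes X\colon\cD\to\cC_1$ then preserves colimits.
It is $\cD$-linear, since $\cD$ is generated by dualizable objects.
By invertibility of $\cC_1$, it is given by tensoring with an object of $\cC_{-1}$.
The unit and counit exhibit this object as the dual of $X$.
\end{proof}

\subsection{Synthetic objects}\label{ssec:syn}

Let $\cC^{\mathrm{dbl}}\subseteq\cC$ be the dualizable objects.
Let $\cP\subseteq\cC^{\mathrm{dbl}}$ consist of the retracts of objects $K\otimes X$ with $X\in\cC^{\mathrm{dbl}}$.
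Its objects of degree zero are the finite sums of shifts of $K$.

\begin{definition}
The category $\cS$ of \emph{synthetic objects} is the category of additive functors $\cP^{\mathrm{op}}\to\mathrm{Sp}$, with the pointwise $t$-structure.
Its heart $\cM$ is the category of \emph{Milnor modules}.
For $X\in\cC^{\mathrm{dbl}}$, we put
\[
\nu X=\tau_{\ge0}\hom(-,X)\in\cS,\qquad HX=\pi_0\nu X\in\cM.
\]
\end{definition}

Both categories are graded by $\ZZ/\ell$.
In degree zero, these are the constructions of Hopkins and Lurie~\cite{HL}; see also~\cite{Pst}.

The category $\cS$ is the localization, given by restriction, of the category of additive presheaves of spectra on $\cC^{\mathrm{dbl}}$.
Day convolution satisfies $(F\otimes\nu X)(P)=F(P\otimes X^\vee)$, so the kernel of restriction is a tensor ideal.
Hence $\cS$ and $\cM$ are symmetric monoidal, and so are $\nu$ and $H$.
If $F$ restricts to zero on $\cP$, then $F\otimes\nu K=0$.
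The colimit-preserving extension of $\cC^{\mathrm{dbl}}\subseteq\cC$ therefore descends to a symmetric monoidal \emph{realization} functor $\cS\to\cC$.

We write $Z\sh i=H(\Sigma^i\one)\otimes Z$ for $Z\in\cM$.
The following properties come from the formula for Day convolution, the Yoneda lemma and duality.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M1} The functor $\nu X\otimes-$ is $t$-exact, and $\nu K\otimes-$ is conservative.
\item\label{M2} For $X\in\cC^{\mathrm{dbl}}$ and $P\in\cP$, we have $[X,P]\cong\Hom(HX,HP)$.
\item\label{M3} The category $\cM_0$ is that of graded $\Lambda$-modules, with $HM=K_*M$. On underlying modules, its tensor product is $\otimes_{K_*}$. For odd $p$, its symmetry is the Koszul one.
\end{enumerate}
In particular, $\one\in\cM$ is simple, and $\pi_*P$ is the module of $\Lambda$-invariants of $HP$ for every $P\in\cP$ of degree zero.

\begin{lemma}\label{lem:fp}
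Let $Y$ be the cokernel of $Hf$ for a morphism $f$ in $\cP$.
Then $Y$ is dualizable, and $Y\otimes HK\cong HP$ for some $P\in\cP$.
\end{lemma}
\begin{proof}
The second claim follows from Lemma~\ref{lem:split}.
For the first, we must show that $\ker(Hf^\vee)\otimes Z\to\ker(Hf^\vee\otimes Z)$ is an isomorphism for all $Z\in\cM$.
By~\ref{M1}, we may check this after tensoring with $HK$, where $f^\vee$ becomes split.
\end{proof}

For $\alpha\in V^*$, put $\alpha_i=\alpha(u_i)$ and
\[
Q_\alpha=u\sum_i\alpha_iQ_i\in\Lambda.
\]
This is a natural transformation $Z\sh1\to Z$ on $\cM_0$. It squares to zero and satisfies the Leibniz rule on tensor products.
For $v\in\fm$, we have an extension
\[
0\longrightarrow\one\longrightarrow H(E/v)\xrightarrow{\ \epsilon\ }\one\sh1\longrightarrow0.
\]
This identifies $V$ with $\Ext^1(\one\sh1,\one)$, and $Q_\alpha$ sends the top generator of $H(E/v)$ to $\pm\alpha(v)u$.
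A natural derivation is determined by its values on the $H(E/u_i)$, whose tensor product generates $\cM_0$.
Thus $Q_\alpha$ depends only on $\alpha\otimes u\in V^*\otimes K_2$.

\subsection{The Postnikov tower of the unit}\label{ssec:post}

Write $\Gamma=\hom_{\cS}(\one,-)$ and $I=\Sigma\nu(\Sigma^{-1}\one)$.
The object $I$ is invertible, and its tensor powers are $I^j=\tau_{\ge j}\one$ for $j\ge0$.
We put $\one_{\le j}=\one/I^{j+1}$. Modules over $\one_{\le0}$ form the derived category of $\cM$.

\begin{lemma}\label{lem:homotopy}
For $a\le b$ and all $i$, there is a natural isomorphism
\[
\pi_i\Gamma(I^a/I^{b})\cong\fm^{a-i}E_i/\fm^{b-i}E_i,
\]
where $\fm^s=E_0$ for $s\le0$. In particular, these groups vanish for odd $i$.
\end{lemma}
\begin{proof}
Since $\Lambda$ is exterior,
\[
\pi_i\Gamma(I^j/I^{j+1})=\Ext^{j-i}_\Lambda(\one,\one\sh{-j})=\Sym^{j-i}(V)\otimes K_i.
\]
These groups are even, so all long exact sequences of the tower are short exact.
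The functor $\nu$ gives a map $E_i\to\pi_i\Gamma(I^i)$.
An element $v\in\fm$ lifts to $\pi_0\Gamma(I)$, where it is detected by the extension $H(E/v)$.
Hence $E_i/\fm^{b-i}E_i\to\pi_i\Gamma(I^{a}/I^b)$ is an isomorphism on associated graded groups when $a\le i$.
The general case follows by passing to a step of the filtration.
\end{proof}

For a connective commutative algebra $C$ in $\cS$, let $\pic(C)$ be the Picard spectrum of connective $C$-modules, and let $\Pic(C)=\pi_0\pic(C)$.
We use two standard facts.
Connective modules satisfy Milnor patching along $\pi_0$-surjections; the proof of~\cite[Theorem~16.2.0.2]{SAG} applies unchanged in $\cS$.
A map of connective commutative algebras whose fiber lies in degrees $[j,2j-1]$ is a square-zero extension~\cite[Theorem~7.4.1.26]{HA}.

\begin{lemma}\label{lem:pic}
Let $J$ be a connective $C$-module.
\begin{enumerate}
\item The fiber of $\pic(C\oplus J)\to\pic(C)$ is naturally $\tau_{\ge0}\Sigma\Gamma J$.
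\item A square-zero extension $C'\to C$ by $J$ gives a natural exact sequence
\[
\pi_{-1}\Gamma J\longrightarrow\Pic(C')\longrightarrow\Pic(C)\longrightarrow\pi_{-2}\Gamma J.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Call the fiber $F(J)$.
By patching, $F(J)\simeq\Omega F(\Sigma J)$. This is the anima of units of $C\oplus\Sigma J$ lying over $1$, which is $\Omega^\infty\Sigma\Gamma J$.
Both functors of $J$ preserve finite products, so their spectrum structures agree.
The second claim follows by patching $C'=C\times_{C\oplus\Sigma J}C$.
\end{proof}

\section{An invertible Milnor module}\label{sec:inv}

In this section, we show that $\cM_1$ has an invertible object.
We define the obstruction in Section~\ref{ssec:inner}, derive an equation for it in Section~\ref{ssec:massey}, and solve this equation in Section~\ref{ssec:vanish}.

By Proposition~\ref{prop:dbl}, we can fix an indecomposable $X\in\cP$ of degree one.
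Let $A=X\otimes X^\vee$, an $\mathbb E_1$-algebra in $\cD$.
The ring $\pi_0A$ is a finite-dimensional local $k$-algebra.
We have $A^{\otimes\ell}\simeq\End(M)$, where $M=X^{\otimes\ell}\in\cD$ is a nonzero finite sum of shifts of $K$.
In equations between scalars, we omit powers of $u$.

\subsection{Inner derivations}\label{ssec:inner}

Commutators are always formed using the symmetry of $\cM$.

\begin{lemma}[Skolem--Noether]\label{lem:SN}
Let $Y\in\cM$ be nonzero, homogeneous and dualizable, and let $D=Y\otimes Y^\vee$. There is an exact sequence
\[
0\longrightarrow\one\longrightarrow D\xrightarrow{\ \ad\ }\underline{\Der}(D)\longrightarrow0
\]
in $\cM_0$, where $\underline{\Der}(D)\subseteq\underline{\End}(D)$ is the object of derivations.
\end{lemma}
\begin{proof}
The internal Hochschild cochains $\underline{\Hom}(D^{\otimes m},D)$ are dual to $(Y^\vee\otimes Y)^{\otimes m+1}$, and the differential is dual to the alternating sum of evaluations.
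The evaluation $Y^\vee\otimes Y\to\one$ is nonzero, hence surjective.
This complex is therefore a resolution of $\one$, as one checks on underlying $K_*$-modules.
\end{proof}

\begin{construction}\label{cons:b}
Let $\alpha\in V^*$.
Pulling back the sequence of Lemma~\ref{lem:SN} along $Q_\alpha\colon\one\sh1\to\underline{\Der}(HA)$ gives a class
\[
b(\alpha)=\sum_ib_i(\alpha)u_i\in V,
\]
which is linear in $\alpha$.
Put $v(\alpha)=\sum_i[b_i(\alpha)]u_i\in\fm$.
By~\ref{M2}, we obtain a unital map $q_\alpha\colon E/v(\alpha)\to A$ such that
\begin{equation}\label{eq:inner}
[q_\alpha(x),a]=\epsilon(x)\,Q_\alpha(a)
\end{equation}
as morphisms $H(E/v(\alpha))\otimes HA\to HA$.
If $b(\alpha)=0$, we regard $q_\alpha$ as the unique element of $\pi_1A$ with $\ad(q_\alpha)=Q_\alpha$.
\end{construction}

Applying~\eqref{eq:inner} to the image of $q_{\alpha'}$ gives
\begin{equation}\label{eq:comm}
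[q_\alpha,q_{\alpha'}]=\pm\,\alpha(b(\alpha'))\cdot\epsilon\otimes\epsilon.
\end{equation}
Both the commutator and $\epsilon\otimes\epsilon$ change sign under the symmetry.
Hence the bilinear form $\alpha(b(\alpha'))$ is symmetric.
Intrinsically, $b$ is an element of $V\otimes V\otimes K_{-2}$.

\subsection{A Massey cube}\label{ssec:massey}

We first work with graded objects of $\cD$, and call the grading the \emph{weight}.
Let $R$ be the free graded commutative algebra on a class $v$ of degree $0$ and weight $1$, and a class $w$ of degree $2$ and weight $2$.
Its weight pieces are finite free even $E$-modules~\cite{StrSym}, and multiplication by $v$ is split injective, by the stable splitting of the $\B\Sigma_m$.
Put $\bar R=R/v$. In low weights,
\begin{equation}\label{eq:weights}
\bar R_0=E,\qquad \bar R_1=0,\qquad \bar R_2=E[\B\Sigma_2]/E\oplus Ew,\qquad \bar R_3=E[\B\Sigma_3]/E[\B\Sigma_2].
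\end{equation}
The first summand of $\bar R_2$ vanishes unless $p=2$, and $\bar R_3$ vanishes unless $p=3$.
Homotopy classes of $E[\B\Sigma_m]\subseteq R_m$ are the power operations of weight $m$ applied to $v$.

Suppose that an $\mathbb E_1$-$E$-algebra has a class $q\in\pi_1$ and a homotopy $q^2\simeq c$, where $c$ is a scalar.
The \emph{Massey cube} of $q$ is the class in $\pi_4$ given by the loop
\begin{equation}\label{eq:loop}
q^3\simeq cq\simeq qc\simeq q^3,
\end{equation}
where the middle homotopy expresses that scalars are central.
For $c=0$, it belongs to the Toda bracket $\langle q,q,q\rangle$.

\begin{construction}\label{cons:B}
Let $T$ be the free $\mathbb E_1$-$R$-algebra on a nullhomotopy $q$ of $v$.
In weights at most $2$, the cofiber of $\bar R\to T$ is the single cell $q^2$.
As $\bar R$ is even, this cell lifts to a class $\gamma\in\pi_2T$ of weight $2$.
We choose $\gamma$ to be defined over the free commutative algebra on $v$.
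Let $B$ be obtained from $T$ by attaching an $\mathbb E_1$-cell $r$ that identifies $\gamma$ with $w$.

In weights at most $3$, the cofiber of $\bar R\to B$ has cells $q^2,r,q^3,qr,rq$.
The cell $r$ cancels $q^2$, and each of $qr$ and $rq$ is attached to $q^3$ by a unit.
What remains is one copy of $\Sigma^4E$ in weight $3$.
By evenness, in weights at most $3$ we have
\[
B\simeq\bar R\oplus E\mu,\qquad\mu\in\pi_4B_3.
\]
We choose $\mu$ so that it specializes at $v=0$ to the Massey cube of $q$, which generates this copy of $\Sigma^4E$.
We write $B(v',w')$ for the base change of $B$ along $(v,w)\mapsto(v',w')$.
\end{construction}

\begin{lemma}\label{lem:w}
For some $w(\alpha)\in E_2$, the map $q_\alpha$ extends to an algebra map $B(v(\alpha),w(\alpha))\to A$.
\end{lemma}
\begin{proof}
We must show that the image of $\gamma$ in $\pi_2A\subseteq HA$ is a scalar.
By Lemma~\ref{lem:SN}, it suffices to show that $\ad(\gamma)=0$.
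If $b(\alpha)=0$, then $\gamma=q_\alpha^2$ and $\ad(\gamma)=Q_\alpha^2=0$.

Otherwise, let $N=H(E/v(\alpha))$ and consider
\[
N\sh1\longrightarrow\underline{\End}(HA),\qquad x\longmapsto q_\alpha(x)\,Q_\alpha.
\]
The socle of the source is $\one\sh1$. It maps nontrivially, because $Q_\alpha\ne0$ on $HA$. So the map is injective.
The class $\gamma$ lies in the image of the multiplication $N\otimes N\to HA$.
By~\eqref{eq:inner}, the Leibniz rule and $Q_\alpha^2=0$, the commutator with a product of two elements of $N$ lies in $N\sh1$.
Thus $\ad(\gamma)$ is an invariant of $N\sh1$ of even degree, and so it is zero.
\end{proof}

Let $\Pow\colon E_0\to E^0(\B C_p)$ be the total power operation.
For $p=2$, define $\tilde\Pow\colon E_0\to E_0/2$ by
\[
\Pow(x)=x^2+\tilde\Pow(x)y\quad\text{in}\quad E^0(\mathbb{RP}^2)=E_0[y]/(2y,y^2),
\]
and similarly for even commutative $E$-algebras.
For a non-zero-divisor $x$ in such an algebra, the commutator of any product on the quotient by $x$ is a scalar multiple of the projection to the top cell.
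Strickland showed that this scalar is $\tilde\Pow(x)$ modulo $(2,x)$~\cite[Proposition~3.1]{StrProd}.

Put $(e_1,\dots,e_p)=(1-p,1,\dots,1)$.
Since $\sum e_i=0$, the nullhomotopies of $v$ in the $p$ factors of $B^{\otimes_Rp}$ define a class $\zeta=\sum e_iq^{(i)}$ of degree $1$ and weight $1$.

\begin{lemma}\label{lem:universal}
There are power operations $\theta$ and $\kappa$ of weights $2$ and $3$, and a map of graded $R$-algebras
\[
B(0,c)\longrightarrow B^{\otimes_Rp},\qquad c=p(p-1)w+\theta(v),
\]
with $q\mapsto\zeta$ and $\mu\mapsto\sum_ie_i^3\mu^{(i)}+\kappa(v)$. Moreover:
\begin{enumerate}
\item If $p\ne3$, then $\kappa=0$.
\item If $p$ is odd, then $\theta=0$, and the commutator $\bar R\otimes_R\bar R\to B$ is $\pm2w$ on the top cell.
\item If $p=2$, then $c\equiv\tilde\Pow(v)$ modulo $(2,v^2)$, and this commutator is $\pm c$ on the top cell.
\end{enumerate}
\end{lemma}
\begin{proof}
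As $\bar R$ is even, $v$ acts on it by zero.
Hence $\bar R^{\otimes_Rp}$ is a sum of shifts of $\bar R$, indexed by the square-free monomials in $p-1$ classes of degree $1$ and weight $1$.
By~\eqref{eq:weights}, the even homotopy of $B^{\otimes_Rp}$ in weight $2$ is spanned by $\pi_*\bar R_2$ and the quadratic monomials.
In weight $3$, it is spanned by $\pi_*\bar R_3$ and the $\mu^{(i)}$.

At $v=w=0$, the quadratic monomials remain independent and $\zeta^2$ becomes zero.
So $\zeta^2$ lies in $\pi_2\bar R_2$.
At $v=0$, it becomes $\sum e_i^2w=p(p-1)w$.
This gives $\theta$ and the required map, and we may take $\theta=0$ for odd $p$.

The image of $\mu$ has the form $\sum\lambda_i\mu^{(i)}+\kappa(v)$, and we may take $\kappa=0$ for $p\ne3$.
To find $\lambda_i$, set $v=w=0$ and apply the augmentation to all factors but the $i$-th.
This gives a graded endomorphism of $B(0,0)$ with $q\mapsto e_iq$.
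In $B(0,0)$, the bracket $\mu=\langle q,q,q\rangle$ has no indeterminacy, since the part of weight $2$ vanishes.
Hence $\lambda_i=e_i^3$.

In weights at most $2$, the multiplication of $B$ is a product on $\bar R$.
Its commutator is given by some $c'\in\pi_2\bar R_2$ on the top cell.
For odd $p$, setting $v=0$ shows that $c'=\pm2w$.

Let $p=2$.
The ring $\pi_*(\bar R\otimes_R\bar R^{\mathrm{op}})$ acts on the even module $\pi_*\bar R$, so $\zeta^2=0$ in this ring.
Replacing $\bar R^{\mathrm{op}}$ by $\bar R$ changes $\zeta^2$ by $\pm c'$.
Thus $c'=\pm c$ in $\pi_2\bar R_2$.
Strickland's formula, applied to the completed sum of the $R_m$, gives $c\equiv\tilde\Pow(v)$ modulo $(2,v)$.
The claim is the part of weight $2$ of this congruence.
\end{proof}

We next compute the Massey cube using the $E$-module $M$.
Let $Q_M\in\pi_1\End(M)$ be the class that induces $Q_\alpha$ on $HM$.

\begin{lemma}\label{lem:module}
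Let $c\in E_2$, and choose a homotopy $Q_M^2\simeq c$.
Then $c\in\fm E_2$, and the Massey cube of $Q_M$ acts on $\pi_*M$ as the scalar $\pm\alpha(c)$.
\end{lemma}
\begin{proof}
Since $\pi_*M$ consists of invariants, $Q_M$ acts on it by zero.
So does $c$, which gives $c\in\fm E_2$.
Choose a nullhomotopy $h$ of $c$ on $M$.
It writes the loop~\eqref{eq:loop} as the sum of an element of $\langle Q_M,Q_M,Q_M\rangle$ and the loop
\[
0\simeq cQ_M\simeq Q_Mc\simeq0.
\]
The first summand kills every $x\in\pi_*M$, because
\[
\langle Q_M,Q_M,Q_M\rangle x=\pm Q_M\langle Q_M,Q_M,x\rangle=0.
\]
The second is the off-diagonal entry of $Q_M\otimes E/c$ for the splitting $M\otimes E/c\simeq M\oplus\Sigma^3M$ given by $h$.
On the invariants $\pi_*(M\otimes E/c)\subseteq HM\otimes H(E/c)$, the Leibniz rule gives $Q_M\otimes1=-1\otimes Q_\alpha$.
So this entry acts on $\pi_*M$ by $\pm\alpha(c)$.
\end{proof}

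\begin{proposition}\label{prop:equation}
Assume $\ell=p$. For $\alpha\in V^*$, put $c(\alpha)=p(p-1)w(\alpha)+\theta(v(\alpha))$.
Then $c(\alpha)\in\fm E_2$ and
\[
\alpha(c(\alpha))=\pm\kappa(v(\alpha))\quad\text{in }k.
\]
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:w} and~\ref{lem:universal} give an algebra map $B(0,c(\alpha))\to A^{\otimes p}=\End(M)$ with $q\mapsto\zeta$.
Since $e_i\equiv1\pmod p$, we have $\ad(\zeta)=Q_\alpha=\ad(Q_M)$ on $H\End(M)$.
The center of this algebra is even by Lemma~\ref{lem:SN}, so $\zeta=Q_M$.

The image of $\mu$ in $\pi_4A$ is a scalar plus a nilpotent element, since $\pi_0A$ is local.
The $\mu^{(i)}$ commute and $\sum e_i^3\equiv0\pmod p$.
Hence $\sum e_i^3\mu^{(i)}$ is nilpotent.
The claim follows by comparing the formula of Lemma~\ref{lem:universal} with Lemma~\ref{lem:module}.
\end{proof}

\subsection{Vanishing of the obstruction}\label{ssec:vanish}

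We need one more lemma at each small prime.
The first is a form of Strickland's computation for $MU$~\cite{StrProd}.

\begin{lemma}\label{lem:Ptilde}
Let $p=2$. Modulo $(u_0,\dots,u_i)$, the element $\tilde\Pow(u_i)$ is a unit multiple of $u_{i+1}$.
Modulo $(2,\fm^2)$, we have $\tilde\Pow(\sum[b_i]u_i)\equiv\sum b_i^2\tilde\Pow(u_i)$.
\end{lemma}
\begin{proof}
The operation $\Pow$ is multiplicative, sends $[b]$ to $[b]^2$, and satisfies
\[
\Pow(x+x')=\Pow(x)+\Pow(x')+xx'\tr(1),\qquad\tr(1)=[2](y)/y.
\]
This proves the second claim, and also the first for $i=0$.

For $i\ge1$, work over $E_0[y]/(u_0,\dots,u_i,y^2)$, where $\tr(1)=0$.
There $\Pow$ is a ring map. It classifies the target of an isogeny $f$ out of the universal deformation, where $f(x)$ is a unit times $x(x+y)$~\cite{AHS}.
By induction, $\Pow(u_j)=0$ for $j<i$.
Compare the coefficients of $x^{2^{i+1}}$ in $f([2](x))=[2](f(x))$.
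Up to units, they are $yu_{i+1}$ and $\Pow(u_i)$.
\end{proof}

We write $\mathrm{Cl}=K_*[\xi]$ for the graded field with $|\xi|=1$ and $\xi^2=u$.
A graded division algebra of finite dimension over $K_*$ is either $K_*$ or $\mathrm{Cl}$.
For odd $p$, the algebra $\mathrm{Cl}$ cannot underlie $Y\otimes Y^\vee$ for a dualizable $Y\in\cM_1$.
Indeed, the evaluation is a nonzero even functional that kills commutators, whereas $u=[\xi,\xi]/2$.

\begin{lemma}\label{lem:31}
If $\ell=p=3$ and $n=1$, then $b=0$.
\end{lemma}
\begin{proof}
Suppose that $b\ne0$.
The superalgebra $HA$ is central simple, since $HA\otimes HA^{\mathrm{op}}\cong\underline{\End}(HA)$.
By~\eqref{eq:inner} and~\eqref{eq:comm}, it contains a copy of $\mathrm{Cl}$ whose centralizer is $\ker Q_0=\pi_*A$.
Thus $HA\cong\mathrm{Cl}\otimes\pi_*A$, and $\pi_*A$ is central simple with $\pi_0A$ local.
It cannot be $K_*$, by the preceding paragraph, so it is $\mathrm{Cl}$.
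It follows that $X\simeq\Sigma X$, and that $HA\cong\End(U)$ for a super vector space $U$ of dimension $(1|1)$.

The object $M=X^{\otimes3}$ carries an action of $C_3$.
We have $\End(K_*M)\cong\End(U^{\otimes3})$ equivariantly.
As $k^\times$ has no $3$-torsion, this gives $K_*M\cong U^{\otimes3}$ as representations.
The page $\hat H^*(C_3;K_*M)$ of the Tate spectral sequence is therefore free over
\[
\hat H^*(C_3;K_*)=K_*[y^{\pm1}]\otimes\Lambda[a]
\]
on an even class $x_0$ and an odd class $x_1$. Here $a\in\hat H^1$ and $y\in\hat H^2$.
By parity, $d_2x_0=\lambda_0yx_1$ and $d_2x_1=\lambda_1yx_0$ for some scalars, and $d_2^2=0$ gives $\lambda_0\lambda_1=0$.
The isomorphism $X\simeq\Sigma X$ and the Thom isomorphism give an equivariant isomorphism $M\simeq\Sigma^3M$, which exchanges the two generators.
So $\lambda_0=\lambda_1=0$.

The same holds for $M^\vee$.
The $E_2$-page for $M\otimes M^\vee=A^{\otimes3}$ is spanned by products, so its $d_2$ vanishes too.
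Since $E/3$ is a retract of $A$, we conclude that $d_2=0$ for $(E/3)^{\otimes3}$.

We show that this is false.
Let $x_0$ and $x_1$ now be the cubes of the two generators of $K_*(E/3)$.
The bottom cell of $(E/3)^{\otimes3}$ is equivariantly annihilated by $\Pow(3)=3+8\tr(1)$, which is a unit times $y^2$ in $K^0(\B C_3)$.
So $y^2x_0$ is hit in the homotopy fixed point spectral sequence, by a differential of length at most $4$. The same then holds in the Tate spectral sequence.
The candidates are $d_2(yx_1)$, $d_3(ax_0)$ and $d_4(x_1)$.
The second vanishes, because $a$ survives to the $E_5$-page for $K$.
The third is impossible, because a transposition in $\Sigma_3$ negates $x_1$ and fixes $y^2x_0$.
Hence $d_2\ne0$.
\end{proof}

\begin{proposition}\label{prop:vanish}
We have $b=0$, and $q_\alpha^2=0$ in $\pi_2A$ for every $\alpha\in V^*$.
\end{proposition}
\begin{proof}
Once $b=0$, the element $q_\alpha$ is linear in $\alpha$, and $q_\alpha^2=w(\alpha)$ is a $k$-valued quadratic form.

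\emph{The case $\ell\ne p$.}
Construction~\ref{cons:b}, applied to $A^{\otimes\ell}$, gives the Baer sum $\ell b(\alpha)$.
It vanishes, because $Q_\alpha=\ad(Q_M)$. So $b=0$.
Then $\sum_iq_\alpha^{(i)}=Q_M$, and squaring gives $\ell w(\alpha)=0$ in $k$.

\emph{The case $\ell=p\ge5$.}
By~\eqref{eq:comm} and Lemma~\ref{lem:universal}, we have $2w(\alpha)=\pm\alpha(b(\alpha))$ in $k$.
Proposition~\ref{prop:equation} reads $\alpha_0\cdot\alpha(b(\alpha))=0$.
Since $k$ is infinite and $b$ is symmetric, both $b$ and $w$ vanish.

\emph{The case $\ell=p=3$.}
An operation of weight $3$ satisfies $\kappa([\lambda]x)=[\lambda]^3\kappa(x)$, and $\kappa(x+x')\equiv\kappa(x)+\kappa(x')$ modulo $xx'$.
So Proposition~\ref{prop:equation} now reads
\[
\alpha_0\cdot\alpha(b(\alpha))=\sum_i\kappa_i\,b_i(\alpha)^3,
\]
with constants $\kappa_i\in k$ that depend only on $E$.
The right-hand side is the cube of a linear form.
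Hence $b=t\,u_0\otimes u_0\otimes u^{-1}$ for some $t\in k$ with $t=\kappa_0t^3$.

The subgroup $\FF_{p^n}^\times\subseteq\GG_n$ fixes $u_0$ and acts faithfully by scalars on $K_2$.
Transporting $(\cC,X)$ along its elements, we see that every element of $\FF_{p^n}t$ solves the same equation.
This equation has at most three solutions, so $t=0$ if $n\ge2$.
The case $n=1$ is Lemma~\ref{lem:31}.
As before, $b=0$ implies that $w$ vanishes in $k$.

\emph{The case $\ell=p=2$.}
We have $c(\alpha)\in\fm E_2$ and $\alpha(c(\alpha))=0$.
By~\eqref{eq:comm} and Lemma~\ref{lem:universal}, the first condition says that $\alpha(b(\alpha))=0$. So $b$ is alternating.
By Lemmas~\ref{lem:universal} and~\ref{lem:Ptilde}, it also gives $b_{n-1}=0$.
On the hyperplane $\alpha_0=0$, the second condition becomes
\[
\sum_{i=0}^{n-2}\alpha(\tilde\Pow(u_i))\,b_i(\alpha)^2=0.
\]
By Lemma~\ref{lem:Ptilde}, the linear forms $\alpha(\tilde\Pow(u_i))$ are coordinates on this hyperplane.
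Differentiating with respect to them shows that every $b_i$ vanishes there.
An alternating form of rank at most one is zero, so $b=0$.
Now $c(\alpha)=2w(\alpha)$, and the second condition reads $\alpha_0w(\alpha)=0$.
Hence the quadratic form $w$ vanishes.
\end{proof}

\begin{theorem}\label{thm:milnor}
There is an invertible Milnor module $\bar L\in\cM_1$ such that $\bar L\otimes HK\cong HP$ for some $P\in\cP$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:vanish}, the $q_\alpha$ generate an action of an exterior algebra on $HX$.
The quotient $Y$ of $HX$ by their images is therefore nonzero. It is dualizable by Lemma~\ref{lem:fp}.
Left and right multiplication by $q_\alpha$ vanish on the subquotient $Y\otimes Y^\vee$ of $HA$.
Hence $Q_\alpha=\ad(q_\alpha)$ vanishes there.

Thus $Y\otimes Y^\vee$ is a sum of shifts of $\one$, and is the graded endomorphism ring of $Y$.
It is a graded central simple algebra over $K_*$.
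For an indecomposable summand $\bar L$ of $Y$, the algebra $\bar L\otimes\bar L^\vee$ is then $K_*$ or $\mathrm{Cl}$.
We have excluded $\mathrm{Cl}$ for odd $p$. For $p=2$, it is commutative, and is excluded by Lemma~\ref{lem:SN}.
So $\bar L$ is invertible. The last claim follows from Lemma~\ref{lem:fp}.
\end{proof}

\section{Lifting invertible objects}\label{sec:lift}

The Milnor module $\bar L$ is flat, since $\bar L\otimes HK$ is projective.
It therefore defines an element of $\Pic(\one_{\le0})$.
We lift it to $\one_{\le1}$ in Section~\ref{ssec:first}, and through the rest of the Postnikov tower in Section~\ref{ssec:higher}.

\begin{lemma}\label{lem:degzero}
Every element of $\Pic(\one_{\le j})$ of degree zero lifts to $\Pic(\one)$.
\end{lemma}
\begin{proof}
By~\ref{M3}, an invertible object of $\cM_0$ has the form $\one\sh i$, which lifts to $\nu\Sigma^i\one$.
The map $\Pic(\one_{\le j})\to\Pic(\one_{\le0})$ is injective by Lemmas~\ref{lem:homotopy} and~\ref{lem:pic}.
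\end{proof}

\subsection{The first obstruction}\label{ssec:first}

The map $\one_{\le2}\to\one_{\le0}$ is not a square-zero extension, so we study it by descent.
For a cosimplicial spectrum $F$ with normalized cochains $\Nor^mF$, put
\[
\Ob(F)=\pi_{-1}\fib(\Tot^2F\to F^0).
\]
There is a boundary map $\partial\colon\pi_0F^0\to\Ob(F)$ and an exact sequence
\begin{equation}\label{eq:ob}
\pi_1\Nor^1F\longrightarrow\pi_1\Nor^2F\longrightarrow\Ob(F)\longrightarrow\pi_0\Nor^1F\longrightarrow\pi_0\Nor^2F.
\end{equation}
Let $C^\bullet$ be the Amitsur complex of $\one\to\one_{\le0}$.
Then $\Tot^mC=\one_{\le m}$, and $\Nor^mC=\Sigma^m(I^m/I^{m+1})$ is concentrated in degree $2m$.
Write $W_s=\Sym^s(V)\otimes K_{-2}$.

\begin{lemma}\label{lem:quadratic}
The group $\Ob(\pic C)$ depends only on $\cD$, and sits in a $\GG_n$-equivariant exact sequence
\[
0\longrightarrow W_4\longrightarrow\Ob(\pic C)\longrightarrow W_3\longrightarrow0.
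\]
Let $\phi\colon W_3\to W_4$ be the additive map induced by multiplication by $p$.
For every $x\in W_3$, there is $z\in W_4$ such that
\[
\phi(\lambda x)=\lambda u_0x+\lambda^2z\qquad\text{for all }\lambda\in k^\times.
\]
\end{lemma}
\begin{proof}
Form the cosimplicial graded Rees algebra $\cR=\bigoplus_{m\ge0}\tau_{\ge2m}C$, and put
\[
F_{\cR}=\fib(\pic\cR\to\pic C),\qquad F_{\mathrm{lin}}=\fib(\pic(C\oplus\tau_{\ge2}C)\to\pic C),
\]
using the projections to weight zero.
Truncation to weights at most one gives a map $F_{\cR}\to F_{\mathrm{lin}}$.
For $\lambda\in k^\times$, multiplying weight $m$ by $[\lambda]^m$ and summing gives a map of commutative algebras $\cR\to C$, and hence a map $s_\lambda\colon F_{\cR}\to\pic C$.

The terms of~\eqref{eq:ob} are as follows.
\[
\begin{array}{c|cccc}
F&\pi_1\Nor^1F&\pi_1\Nor^2F&\pi_0\Nor^1F&\pi_0\Nor^2F\\\hline
F_{\mathrm{lin}}&0&W_4&W_3&0\\
F_{\cR}&0&W_4\oplus W_4&W_3&0\\
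\pic C&0&W_4&W_3&0
\end{array}
\]
Indeed, in each row $\Nor^1F$ is the relative Picard spectrum of a trivial square-zero extension by $\Nor^1C$. It is computed by Lemmas~\ref{lem:homotopy} and~\ref{lem:pic}.
The group $\pi_1\Nor^2F$ consists of the units $1+y$ with $y$ a normalized cochain.
Here $\pi_0\Gamma\Nor^2C=W_4$, and in the middle row it occurs in weights $1$ and $2$.
For the last column, $\tau_{\le2}\cR^2$ is a trivial square-zero extension of $\one_{\le0}$ by two copies of $\tau_{\ge2}\cR^1$, which are detected by the two codegeneracies.
So a normalized invertible $\cR^2$-module is trivial over $\tau_{\le2}\cR^2$.
It is then trivial, because $\pi_{-1}\Gamma\Nor^2C=0$. The other two rows are treated in the same way.
All these groups are defined in degree zero, naturally in $E$. This proves the first claim.

By Lemma~\ref{lem:pic}, we have $\Ob(F_{\mathrm{lin}})=\Ob(\Sigma\Gamma C)$. By Lemma~\ref{lem:homotopy}, this group is
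\[
\pi_{-2}\Gamma(I/I^3)=\fm^3E_{-2}/\fm^5E_{-2}.
\]
So if $\tilde x\in\Ob(F_{\cR})$ lifts $x$, then $p\tilde x=(u_0x,z)$ for some $z\in W_4$.
The map $s_\lambda$ acts by $\lambda$ on $W_3$, and by $(y,z)\mapsto\lambda y+\lambda^2z$ on $W_4\oplus W_4$.
Applying it to $\tilde x$ gives the formula.
\end{proof}

\begin{lemma}\label{lem:injective}
If $p^n>2$, then $\phi$ is injective.
\end{lemma}
\begin{proof}
For odd $p$, the identity $\phi(-x)=-\phi(x)$ gives $z=0$. So $\phi(x)=u_0x$.

Let $p=2$ and $n\ge2$, and suppose that $\ker\phi\ne0$.
The strict automorphisms in $\GG_n$ act trivially on $K_*$, and act on $V$ through a finite $p$-group.
They therefore fix a nonzero $x\in\ker\phi$, which we view as a cubic form on $V^*$.
Their action is given by the right unit formula~\cite[Theorem~A2.2.5]{Rav}, which reads
\[
g(u_i)\equiv\sum_{j\le i}u_j\,t_{i-j}(g)^{p^j}\pmod{\fm^2}.
\]
Here $t_0=1$, and $(t_1,\dots,t_{n-1})$ takes every value in $\FF_{p^n}^{\,n-1}$.
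So $x$ is constant on the orbit $\{1\}\times\FF_{p^n}^{\,n-1}$ of $(1,0,\dots,0)$.
As $3<p^n$, it follows that $x$ is a scalar multiple of $u_0^3u^{-1}$.

The action of $\FF_{p^n}^\times\subseteq\GG_n$ now shows that $\lambda x\in\ker\phi$ for all $\lambda\in\FF_{p^n}^\times$.
Thus $u_0x+\lambda z=0$ for at least two values of $\lambda$. This forces $x=0$, a contradiction.
\end{proof}

Since $\one_{\le1}=C^0\times_{C^1}C^0$, patching shows that $\bar L$ lifts to $\one_{\le1}$ exactly when its two base changes to $C^1$ are isomorphic.
Equivalently, the image of $\partial\bar L$ in $W_3$ is zero.

\begin{lemma}\label{lem:21}
If $\ell=p=2$ and $n=1$, then $\bar L$ lifts to $\one_{\le1}$.
\end{lemma}
\begin{proof}
Here $K=E/2$. Choose $P\in\cP$ with $HP=\bar L\otimes HK$.
By~\ref{M2}, the Bockstein of $K$ induces a map $P\to\Sigma P$. Its fiber $P'$ sits in an exact sequence
\[
0\longrightarrow\bar L\sh1\longrightarrow HP'\longrightarrow\bar L\longrightarrow0.
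\]
Suppose that it splits. Then the first obstruction vanishes, as in~\cite{BKS}.
Indeed, $\nu P'$ identifies the two base changes of $HP'$ to $C^1$, by the identity on $\pi_0$.
The component between the two base changes of the summand $\bar L$ is an isomorphism on $\pi_0$, and hence an isomorphism.

Suppose that it does not split.
As $\dim V=1$, we get $HP'\cong H\Sigma P$, and so $P'\simeq\Sigma P$ by~\ref{M2}.
Thus there is a cofiber sequence
\begin{equation}\label{eq:triangle}
P\longrightarrow\Sigma P\longrightarrow P.
\end{equation}
We rule this out by counting lengths.
For an $E$-module $N$ with homotopy groups of finite length, let $\chi(N)$ be the length of $\pi_0N$ minus that of $\pi_1N$.
For $Z\in\cC_1$, put $e(Z)=\chi((Z\otimes Z)^{hC_2})$ whenever this is defined.

We first show that $e(P)$ is defined and nonzero.
The group $C_2$ acts trivially on $\bar L^{\otimes2}$, because $k^\times$ has no $2$-torsion.
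So the representation $K_*(P\otimes P)$ is a shift of $K_*(K\otimes K)$, which has dimension $(2|2)$.
The symmetry exchanges the two middle cells of $K\otimes K$.
It also moves the top cell, since the commutator scalar $\tilde\Pow(2)$ of $K$ is a unit.
Hence the representation is free, and $K_*((P\otimes P)^{hC_2})$ has dimension $(1|1)$.
Since $2$ is null on $P$, both $\Pow(2)=2+\tr(1)$ and $2\tr(1)$ are equivariantly null on $P\otimes P$. Therefore so is $4$.
It follows that $(P\otimes P)^{hC_2}$ is a shift of $E/2$ or $E/4$, and $e(P)\ne0$.

A cofiber sequence $Z'\to Z\to Z''$ gives an equivariant filtration of $Z\otimes Z$.
Its graded pieces are $Z'\otimes Z'$, the object induced from $Z'\otimes Z''$, and $Z''\otimes Z''$. So
\[
e(Z)=e(Z')+\chi(Z'\otimes Z'')+e(Z'').
\]
We have $P\otimes P\simeq K\oplus\Sigma K$, so the middle term vanishes for shifts of $P$.
The sequence $P\to0\to\Sigma P$ gives $e(\Sigma P)=-e(P)$, while~\eqref{eq:triangle} gives $e(\Sigma P)=2e(P)$.
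This contradicts $e(P)\ne0$.
\end{proof}

\begin{proposition}\label{prop:first}
The Milnor module $\bar L$ lifts to $\Pic(\one_{\le1})$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:degzero}, the module $\bar L^{\otimes\ell}$ comes from $\Pic(\one)$. So $\ell\,\partial\bar L=0$.
Let $x\in W_3$ be the image of $\partial\bar L$.
If $\ell\ne p$, then $x=0$.
If $\ell=p$, then $\phi(x)=0$, and we conclude by Lemmas~\ref{lem:injective} and~\ref{lem:21}.
\end{proof}

\subsection{The higher obstructions}\label{ssec:higher}

\begin{theorem}\label{thm:invertible}
Every $\ZZ/\ell$-graded extension of $\cD$ has an invertible object of degree one.
\end{theorem}
\begin{proof}
Let $j\ge2$, and suppose that $\bar L$ has been lifted to $L_{j-1}\in\Pic(\one_{\le j-1})$.
Proposition~\ref{prop:first} provides this for $j=2$.
The map $\one_{\le j+1}\to\one_{\le j-1}$ is a square-zero extension.
By Lemmas~\ref{lem:homotopy} and~\ref{lem:pic}, the obstruction to lifting $L_{j-1}$ along it is an element
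\[
o\in\fm^{j+2}E_{-2}/\fm^{j+4}E_{-2}.
\]
By Lemma~\ref{lem:degzero}, we have $\ell o=0$.
Multiplication by $u_0$ is injective on $\Sym(V)$, so $o$ vanishes modulo $\fm^{j+3}$.
This reduction is the obstruction to lifting to $\one_{\le j}$.

We obtain a compatible system $L_j\in\Pic(\one_{\le j})$.
Postnikov towers converge in $\cS$, so the limit is an invertible synthetic object of degree one.
Its realization is an invertible object of $\cC$ lying in $\cC_1$.
\end{proof}

\section{Galois-closedness}\label{sec:strict}

In Section~\ref{ssec:fiber}, we trivialize $\cC$ after extending the field $k$.
In Section~\ref{ssec:descent}, we remove the field extension and prove the main theorems.

Write $E(k')$ for the Lubin--Tate spectrum over an algebraically closed field $k'\supseteq k$, and $\cD(k')$ for its $K(n)$-local modules.
We use two results of Burklund, Schlank and Yuan~\cite[Theorem~D and Proposition~8.14]{BSY}.
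\begin{enumerate}[label=(N\arabic*),leftmargin=*]
\item\label{N1} Every nonzero commutative algebra in $\cD$ admits a map of commutative $E$-algebras to some $E(k')$.
\item\label{N2} For every such $k'$, we have $\Map(\ZZ/p,\pic\cD(k'))\simeq\B^{n+1}\ZZ/p$.
\end{enumerate}

\subsection{A fiber functor}\label{ssec:fiber}

Let $L\in\cC_1$ be invertible.
The symmetry of $L\otimes L$ is a square root of $1$ in the domain $E_0$.
Replacing $L$ by $\Sigma L$ if necessary, we may assume that it is $1$.

\begin{lemma}\label{lem:wreath}
For $m=p^r$, the map $L^{\otimes m}\to(L^{\otimes m})_{h\Sigma_m}$ has a retraction.
\end{lemma}
\begin{proof}
Let $L'$ be a tensor power of $L$.
The action of $C_p$ on $L'^{\otimes p}$ is classified by a map $\B C_p\to\B\mathrm{GL}_1E$ that is trivial on $\pi_1$.
The obstructions to a nullhomotopy lie in the groups $H^{i+1}(C_p;\pi_iE)$ for $i\ge1$.
These vanish, as $E_*$ is even and torsion-free. So the action is trivial.

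A Sylow $p$-subgroup of $\Sigma_m$ is an iterated wreath product of copies of $C_p$.
By induction on $r$, it acts trivially on $L^{\otimes m}$.
Transferring a trivialization gives a map $(L^{\otimes m})_{h\Sigma_m}\to L^{\otimes m}$.
Its restriction to $L^{\otimes m}$ is multiplication by the index of the Sylow subgroup, which is a unit.
\end{proof}

\begin{proposition}\label{prop:fiber}
For some $k'$, there is a $\cD$-linear symmetric monoidal functor $\cC\to\cD(k')$ that sends $L$ to the unit.
\end{proposition}
\begin{proof}
Let $S$ be obtained from the free commutative algebra $\Sym(L)$ in $\cC$ by inverting its generator.
It is the colimit of the objects $L^{\otimes-m}\otimes\Sym(L)$.
By Lemma~\ref{lem:wreath}, the unit map tensored with $K$ is nonzero at every stage.
Since $K$ is compact, $S\ne0$.

The category $\cC$ is generated by the objects $K\otimes L^{\otimes i}$, and $L\otimes S\simeq S$.
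Let $S_0$ be the part of $S$ of degree zero.
The base change functor $\Mod_{S_0}(\cD)\to\Mod_S(\cC)$ is fully faithful, and its image contains a generator. So it is an isomorphism.
In particular $S_0\ne0$, and~\ref{N1} gives a map $S_0\to E(k')$.
The required functor is the composite $\cC\to\Mod_S(\cC)\simeq\Mod_{S_0}(\cD)\to\cD(k')$.
\end{proof}

\subsection{Descent and proof of the main results}\label{ssec:descent}

\begin{lemma}\label{lem:descent}
The map $[\ZZ/p,\Sigma^2\gl_1E]\to[\ZZ/p,\Sigma^2\gl_1E(k')]$ is injective.
\end{lemma}
\begin{proof}
After enlarging $k'$, we may assume that it is an ultrapower of $k$ along a countably incomplete ultrafilter.
We denote ultrapowers along it by $(-)^{\mathcal U}$.

Put $E_{[m]}=\tau_{\ge0}\Gamma(\one_{\le m})$.
By Lemma~\ref{lem:homotopy}, these form a tower of truncated commutative ring spectra with $\pi_iE_{[m]}=E_i/\fm^{m+1-i}E_i$ for $i\ge0$. Its limit is $\tau_{\ge0}E$.
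Likewise, $\lim_mE_{[m]}^{\mathcal U}\simeq\tau_{\ge0}E(k')$, since both sides are the $\fm$-completion of $(\tau_{\ge0}E)^{\mathcal U}$.
Let $G^i_m=[\ZZ/p,\Sigma^i\gl_1E_{[m]}]$.
As the spectrum $\ZZ/p$ is of finite type, the corresponding group for $E_{[m]}^{\mathcal U}$ is $(G^i_m)^{\mathcal U}$.

A class in the kernel therefore vanishes in every $G^2_m$, and so lies in $\lim^1_mG^1_m$.
It suffices to show that the tower $G^1_m$ is pro-zero.
By~\ref{N2}, the group $[\ZZ/p,\Sigma\gl_1E(k')]$ vanishes, and hence so does its quotient $\lim_m(G^1_m)^{\mathcal U}$.

Suppose that for some $m$, all the maps $G^1_r\to G^1_m$ are nonzero.
Choose integers $r(j)\ge m$ that tend to infinity along $\mathcal U$, and elements $g_j\in G^1_{r(j)}$ with nonzero image in $G^1_m$.
They define a nonzero element of $\lim_m(G^1_m)^{\mathcal U}$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:null}
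For every prime $\ell$, every map of spectra $f\colon\ZZ/\ell\to\br$ is null.
\end{theorem}
\begin{proof}
The colimit of $f$ in $\PrL_{\cD}$ is a $\ZZ/\ell$-graded extension $\cC$.
The connective fiber of $f$ classifies pairs of an element $i$ and an isomorphism $\cD\simeq\cC_i$.
It is thus the spectrum of homogeneous invertible objects of $\cC$, and we must find a section of its degree map.

By Theorem~\ref{thm:invertible}, there is an invertible $L\in\cC_1$ with symmetry $1$.
The only invertible objects of $\cD$ are $E$ and $\Sigma E$, and the latter has symmetry $-1$. So $L^{\otimes\ell}\simeq\one$.
The components of the powers of $L$ then form an extension of $\ZZ/\ell$ by $\Sigma\gl_1E$.
It suffices to show that its class $\delta\colon\ZZ/\ell\to\Sigma^2\gl_1E$ is zero.

If $\ell\ne p$, the fiber of $\gl_1E\to k^\times$ is uniquely $\ell$-divisible.
So $\delta$ is determined by a Picard groupoid with homotopy groups $\ZZ/\ell$ and $k^\times$.
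Such a groupoid is classified by the symmetry of a generator, and hence $\delta=0$.

If $\ell=p$, the functor of Proposition~\ref{prop:fiber} extends the map $\Sigma\gl_1E\to\Sigma\gl_1E(k')$ over the extension.
So $\delta$ vanishes over $k'$, and $\delta=0$ by Lemma~\ref{lem:descent}.
\end{proof}

\begin{theorem}\label{thm:closed}
For $k=\overline{\FF}_p$, we have $\Pi\PrL_{\cD}\simeq\mathrm{pt}$.
\end{theorem}
\begin{proof}
We use the following criterion~\cite[Theorem~1.8]{KeiChr}.
Let $\mathcal V$ be virtually orientable of height $h_\ell$ at each prime $\ell$, and assume that $\Pi\mathcal V$ is $1$-connected.
Then $\Pi\mathcal V$ is contractible if and only if
\[
\Map(\ZZ/\ell,\pic\mathcal V)\simeq\B^{h_\ell+1}\ZZ/\ell\qquad\text{for every prime }\ell.
\]
The category $\cD$ is virtually orientable with $h_p=n$ and $h_\ell=0$ for $\ell\ne p$, and $\Pi\cD$ is contractible~\cite[Theorem~6.3]{KeiChr}.
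Hence $\PrL_{\cD}$ is virtually orientable of heights $h_\ell+1$, and $\Pi\PrL_{\cD}$ is $1$-connected~\cite[Corollary~3.9 and Proposition~1.2]{KeiChr}.
The criterion for $\cD$ gives
\[
\Omega\Map(\ZZ/\ell,\br)\simeq\Map(\ZZ/\ell,\pic\cD)\simeq\B^{h_\ell+1}\ZZ/\ell.
\]
By Theorem~\ref{thm:null}, the anima $\Map(\ZZ/\ell,\br)$ is connected, so it is $\B^{h_\ell+2}\ZZ/\ell$.
The criterion now applies to $\PrL_{\cD}$.
\end{proof}

\end{document}
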